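\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small]{titlesec}
\usepackage[textwidth=16.5cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thm*}{Main Theorem}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\thecorx}{\Alph{corx}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Poly}{\mathrm{Poly}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tg}{\tilde\gamma}

\title{On the Density of Geometrically Finite Maps\\ in the Boundaries of Hyperbolic Components of Rational Maps}
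\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that geometrically finite maps are dense in the boundary of every hyperbolic component of rational maps of degree $d\geq2$. We first show that on an open and dense subset of the boundary, exactly one critical point is not attracted by an attracting cycle. If no critical point is captured by a strictly preperiodic Fatou component, then the geometrically finite maps with a parabolic cycle are already dense. The proof uses no puzzle and makes no assumption on the Julia sets.
\end{abstract}

\section{Introduction}

Hyperbolic maps, whose critical points all converge to attracting cycles, form an open subset of the space $\Rat_d$ of rational maps of degree $d\geq 2$. Its connected components are the hyperbolic components. The inside of such a component is well understood through quasiconformal deformation \cite{McS}. Its boundary is usually fractal, and little is known in general about the maps lying on it. For Kleinian groups, McMullen proved that cusps are dense in the boundary of a Bers slice \cite{Mc1} (see also \cite{CCHS}). Canary and Hersonsky proved that geometrically finite groups are dense in the boundary of the quasiconformal deformation space of any geometrically finite group \cite{CH}. McMullen conjectured the analogue of his theorem for the component of $z^d$ among polynomials \cite{Mc2,Mc3}, and the density of geometrically finite maps in that boundary is recorded as a conjecture in \cite{Luo2}. This paper proves the analogue of the Canary--Hersonsky theorem for all hyperbolic components of rational maps.

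The same proof works in the space $\Poly_d$ of monic centered polynomials, so we treat both cases together. Let $\Lambda$ be $\Rat_d$ or $\Poly_d$. For polynomials, $\infty$ counts as an attracting cycle but not as a critical point. Boundaries are taken in $\Lambda$.

\begin{definition*}
A map is \textbf{geometrically finite} if every critical point in its Julia set has a finite orbit. It is a \textbf{cusp} if it has a parabolic cycle. A hyperbolic component is \textbf{capture-free} if, for its maps, every critical point lies in a periodic Fatou component.
\end{definition*}

\begin{thm*}
Let $d\geq2$ and let $\cH$ be any hyperbolic component of $\Rat_d$ or of $\Poly_d$. Then geometrically finite maps are dense in $\partial\cH$. If $\cH$ is capture-free, then geometrically finite cusps are dense in $\partial\cH$.
\end{thm*}

The component may be unbounded and its Julia sets may be disconnected. The central step says that critical points generically leave the basins one at a time.

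\begin{thmx}\label{thm.A}
The maps with exactly one critical point, counted with multiplicity, that is not attracted by an attracting cycle form an open and dense subset of $\partial\cH$.
\end{thmx}

\begin{corx}\label{cor.A}
\begin{enumerate}
\item Geometrically finite cusps are dense in the boundary of the component of $z^d$ in $\Rat_d$ (the quasi-Blaschke products), of the component of $z^d$ in $\Poly_d$, and of the polynomial shift locus.
\item Suppose that each attracting cycle of $\cH$, other than $\infty$ for polynomials, attracts at least two critical points. Then the maps in $\partial\cH$ at which one of these cycles has become indifferent form a nowhere dense subset of $\partial\cH$.
\end{enumerate}
\end{corx}

Earlier results concern one-dimensional slices or polynomials. Boundaries of components are described in \cite{Ro} for cubic polynomials with a fixed critical point, in \cite{Zh} for cubic polynomials with a parabolic fixed point, and in \cite{QRWY} for McMullen maps, where density of cusps is deduced. In higher dimension, Luo classified the geometrically finite polynomials on the boundary of the component of $z^d$ \cite{Luo1}. Cao, Wang and Yin proved rigidity on the part of that boundary where the fixed point stays attracting, and used it to obtain density of cusps in a large subset \cite{CWY1,CWY2}. See \cite{GWW} for other bounded polynomial components. The density statements among these rest on the shrinking of puzzle pieces, and no puzzle is available for general rational maps.

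\paragraph{Strategy of the proof.}
It is easy to push a critical value towards the Julia set. The problem is to reach $\partial\cH$ inside a prescribed open set. There are three difficulties.
\begin{itemize}
\item A boundary map has no known expansion. We choose one that is touched by a ball contained in $\cH$. Inside the ball, critical points enter the basins in a time logarithmic in the distance to the boundary. A pigeonhole argument then gives non-constant rescaling limits of the critical orbits, and through them a nearby boundary map with a preperiodic critical point. The rescaling follows Zalcman \cite{Za} and Tan \cite{Tan}; limits along well chosen scales also appear in \cite{JX}.
\item Several critical points might always leave the basins together. Then $\partial\cH$ would contain a holomorphic curve along which the basins keep their conformal structure, as for an invariant line field. Line fields cannot be excluded in general. We exclude this particular situation by applying Rad\'o's theorem to the rescaling limits.
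\item An open piece of $\partial\cH$ might lie in a hypersurface $|\lambda|=1$, where $\lambda$ is a multiplier. We study the Koenigs coordinates of the critical points as functions of $\lambda$, as Yoccoz did for quadratic polynomials \cite{Yo}, and use the cycles created by parabolic explosion \cite{BC1}. We show that the cycle then attracts only one critical point.
\end{itemize}

\paragraph{Outline of the paper.}
Section \ref{sec.prep} reduces the problem to two kinds of neighborhoods, called regular and neutral boxes. Section \ref{sec.resc} constructs the rescaling limits. Sections \ref{sec.reg} and \ref{sec.neu} prove Theorem \ref{thm.A} in the two kinds of boxes. Section \ref{sec.cusp} constructs cusps and finishes the proofs. Two lemmas on backward orbits are proved in the appendices.

\section{Preparations}\label{sec.prep}

We write $f_t$ for the map $t\in\Lambda$ and $J_t$ for its Julia set. The number of critical points is $M=2d-2$ or $M=d-1$. Convergence of holomorphic maps is locally uniform, and the terms of a sequence need only be defined on an exhaustion of the domain.

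\subsection{Stability on $\overline{\cH}$}

\begin{lemma}\label{lem.stable}
Every holomorphic family contained in $\overline\cH$ is $J$-stable. Every neighborhood of a point of $\partial\cH$ contains points outside $\overline\cH$. No non-empty open subset of $\partial\cH$ lies in a proper analytic subset of $\Lambda$, even locally.
\end{lemma}
\begin{proof}
Attracting cycles persist under perturbation, so their periods are bounded on $\overline\cH$. This implies $J$-stability \cite{MSS}, \cite[Thm.~4.2]{Mc4}. A connected $J$-stable family containing a hyperbolic map consists of hyperbolic maps, which gives the second statement. Thus $\partial\cH$ disconnects every ball that meets it, which a proper analytic subset cannot do.
\end{proof}

\begin{lemma}\label{lem.hurwitz}
Let $O$ be a plane domain. Let $\omega_k:O\to\overline\cH$ and $z_k:O\to\hat\C$ be holomorphic maps converging to $\omega$ and $z$. Suppose that each $z_k$ either stays in the Fatou set of $f_{\omega_k}$ or follows the holomorphic motion of its Julia set. Then the same alternative holds for $z$ and $f_\omega$. In particular, if $\omega$ is constant and $z$ is not, then $z$ omits $J_\omega$.
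\end{lemma}
\begin{proof}
Work on a small disk. A repelling periodic point $y$ along $\omega$ is a limit of repelling periodic points $y_k$ along $\omega_k$. Each $z_k-y_k$ vanishes nowhere or identically, so by Hurwitz's theorem the same is true of $z-y$. Every point of the Julia set moves along a limit of such functions $y$, and we apply Hurwitz's theorem again.
\end{proof}

\subsection{Boxes}

A \textbf{box} is a small connected open set $B\subset\Lambda$ with the following data, holomorphic near $\overline B$:
\begin{itemize}
\item distinct critical points $c_1,\dots,c_M$, and three distinct repelling periodic points $p_1,p_2,p_3$;
\item a set of attracting cycles, called \textbf{persistent}. It contains $\infty$ in the polynomial case, and all its other cycles have non-zero multipliers. The union of their basins is denoted by $\cA_t$;
\item an integer $m$ such that each $c_j$ with $j>m$ lies in $\cA_t$ for all $t$ and never lands on an attracting cycle. Each persistent cycle with non-zero multiplier attracts one of these $c_j$.
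\end{itemize}
Put $\xi^j_n(t)=f_t^n(c_j(t))$. Near the points of a persistent cycle, choose charts $\phi_t$, holomorphic in $t$, in which $f_t$ is $z\mapsto\mu(t)z$, where $\mu$ is a root of the multiplier. At $\infty$ use B\"ottcher's chart $z\mapsto z^d$ in the polynomial case. The \textbf{trap} $T_t$ is the union of small disks $\{|\phi_t|<r\}$. We take $B$ so small that, for some $\delta>0$ and all $t,t'\in B$,
\begin{equation}\label{eq.trap}
f_{t'}\text{ maps the $\delta$-neighborhood of $T_t$ into }T_{t'}.
\end{equation}
Fix $n_0\geq1$ with $\xi^j_{n_0}(t)\in T_t$ for $j>m$. For each cycle with $\mu\neq0$, normalize the charts so that one of the numbers $\phi_t(\xi^j_{n_0}(t))$ is constant. Let $\Pi(t)$ be the list of the numbers $\mu(t)$, of the remaining numbers $\phi_t(\xi^j_{n_0}(t))$, and, if $\Lambda=\Rat_d$, of $p_1(t),p_2(t),p_3(t)$. The list has $\dim\Lambda-m$ entries. Hence
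\begin{equation}\label{eq.dim}
\text{the fibers of $\Pi$ have dimension at least $m$ at each of their points.}
\end{equation}

\subsection{Frozen curves}

A holomorphic map $\omega:\D\to B$ is \textbf{frozen} if $\Pi\circ\omega$ is constant. Then $H_w=\phi_{\omega(w)}^{-1}\circ\phi_{\omega(0)}$ is a conformal conjugacy between the traps, and it carries the orbits of the $c_j$ with $j>m$.

Suppose moreover that $c_1,\dots,c_m$ stay outside $\cA$ along $\omega$. Apply Lemma \ref{lem.lift} with $E$ the finite set of the points $\xi^j_{n_0}(\omega(0))$, $j>m$, and then the $\lambda$-lemma. It shows that $H_w$ extends to an equivariant holomorphic motion $h_w$ of $\overline{\cA}_{\omega(0)}$, which is holomorphic in $z$ on $\cA_{\omega(0)}$. On the boundary $J_{\omega(0)}$ it is the motion of the Julia set.

\begin{proposition}\label{prop.frozen}
Let $\omega$ be frozen, and let $\omega_k:\D\to\cH\cap B$ be holomorphic maps converging to $\omega$. Suppose that for each $j\leq m$ there are a non-periodic point $y_j\in T_{\omega(0)}$ and integers $n_k\geq1$ such that
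\[\xi^j_{n_k}(\omega_k(w))\longrightarrow H_w(y_j).\]
Then $\omega$ is constant. The hypothesis may be dropped for one index $j$, if $c_j$ is the only critical point attracted by a further cycle whose multiplier is non-zero and constant along each $\omega_k$.
\end{proposition}
\begin{proof}
For $j>m$ the hypothesis holds with $y_j=\xi^j_{n_0}(\omega(0))$. Restrict to $|w|<1/2$. Along $\omega_k$, move the trap by $z\mapsto z|z|^{e_k(w)}$ in the charts, where
\[e_k(w)=\frac{\log\big(\mu(\omega_k(w))/\mu(\omega_k(0))\big)}{\log|\mu(\omega_k(0))|}\longrightarrow0,\]
and by the identity in B\"ottcher's chart. This motion is equivariant, it converges to $H_w$, and its Beltrami coefficient tends to $0$. Let $E$ be the union of the closed disks of radius $\epsilon$ about the $y_j$. If there is a further cycle, move a trap for it conformally, with the Koenigs chart normalized by the orbit of its critical point, and add one point of that orbit to $E$.

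For large $k$, Lemma \ref{lem.lift} extends the motion to the points of the basins whose orbits miss $E$. Extend it to the sphere by S\l odkowski's theorem \cite{Sl}. For fixed $|w|<1/4$ we obtain $3$-quasiconformal homeomorphisms. Their Beltrami coefficients tend to $0$ outside the Julia set, which has zero area, and outside the backward orbit of $E$, which has area $O(\epsilon^\beta)$ by Lemma \ref{lem.area}. Let $k\to\infty$ and then $\epsilon\to0$. It follows that $H_w$ is the restriction of a M\"obius map, which conjugates $f_{\omega(0)}$ to $f_{\omega(w)}$ and depends continuously on $w$. This map fixes $p_1,p_2,p_3$, or conjugates two monic centered polynomials. So it is the identity.
\end{proof}

\begin{corollary}\label{cor.indep}
On $\cH$, the multipliers of the attracting cycles and the ratios of Koenigs coordinates of critical points, taken with one reference point for each cycle, are functionally independent.
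\end{corollary}
\begin{proof}
A generic point of $\cH$ lies in a box with $m=0$. By the proposition with $\omega_k=\omega$, the fibers of $\Pi$ contain no curve. So its $\dim\Lambda$ entries are independent.
\end{proof}

\subsection{Adapted boxes}

\begin{definition}
A box meeting $\partial\cH$ is \textbf{adapted} if $c_j(t)\notin\cA_t$ for all $j\leq m$ and all $t\in\partial\cH\cap B$, and if it is of one of two kinds.
\begin{itemize}
\item \textbf{Regular}: all attracting cycles of the maps in $\cH\cap B$ are persistent.
\item \textbf{Neutral}: these maps have exactly one more attracting cycle. Its multiplier $\lambda$ is the first coordinate of a system $(\lambda,w)$ in which $B$ is a polydisk, and $\cH\cap B=\{|\lambda|<1\}$.
\end{itemize}
\end{definition}

In both cases $m\geq1$, and the attracting cycles of the maps in $\partial\cH\cap B$ are the persistent ones. The following observation is used constantly.
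\begin{itemize}
\item[(P)] A connected subset of $B$ that meets $\cH$, and on which some $c_j$ with $j\leq m$ lies in $\cA$, is contained in $\cH$.
\end{itemize}
Indeed, such a set does not meet $\partial\cH$.

\begin{proposition}\label{prop.adapted}
Every open set $\mathcal U$ that meets $\partial\cH$ contains an adapted box.
\end{proposition}
\begin{proof}
We shrink $\mathcal U$ several times, always keeping a point of $\partial\cH$. By Lemma \ref{lem.stable} we can avoid any proper analytic subset. Let $l_0$ bound the periods of the attracting cycles of $\cH$. We may assume that the critical points are simple, and that the cycles of period at most $l_0$ depend holomorphically on $t$ and have non-zero multipliers $\mu_i$, apart from $\infty$ for polynomials. If some point of $\partial\cH\cap\mathcal U$ has as many attracting cycles as the maps of $\cH$, we shrink around it and are in the regular case.

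Otherwise the closed sets $\{|\mu_i|=1\}$ cover $\partial\cH\cap\mathcal U$. After shrinking, one of them covers it and is a smooth hypersurface $Z$ cutting $\mathcal U$ into two connected halves. By Lemma \ref{lem.stable}, exactly one half lies in $\cH$. After shrinking again, each cycle that is attracting on this half is either attracting on $\mathcal U$ or indifferent on all of $Z$, and at least one is of the second kind. If two were, with multipliers $\lambda$ and $\lambda'$, then $\lambda'$ would be constant on the complex level sets of $\lambda$ in $Z$. So $d\lambda\wedge d\lambda'$ would vanish on $Z$, hence identically, against Corollary \ref{cor.indep}. Avoiding the set $d\lambda=0$, we are in the neutral case.

In both cases, shrink around a point of $\partial\cH$ where the number of critical points in $\cA_t$ is maximal. Finally avoid the analytic set where one of these lands on an attracting cycle.
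\end{proof}

Thus Theorem \ref{thm.A} amounts to showing that $m=1$ in every adapted box.

\section{Rescaling limits of critical orbits}\label{sec.resc}

Fix an adapted box $B$. We call $c_j$ \textbf{outgoing} if $j\leq m$ and $c_j(t)\in\cA_t$ for $t\in\cH\cap B$. In a regular box, $c_1,\dots,c_m$ are all outgoing.

\subsection{Entry times}

Let $N_t(z)$ be the first $n$ with $f_t^n(z)\in T_t$, and put $N_j(t)=N_t(c_j(t))$.

\begin{lemma}\label{lem.fast}
Let $\iota:\D\to B$ and $z:\D\to\hat\C$ be holomorphic, with $z(s)$ in the Fatou set of $f_{\iota(s)}$. The maps $s\mapsto f^n_{\iota(s)}(z(s))$ are equicontinuous at $0$, uniformly in $n$, $\iota$ and $z$. In particular, there is $\epsilon_0>0$, depending only on $B$, such that $N_{\iota(s)}(z(s))\leq N_{\iota(0)}(z(0))+1$ for $|s|\leq\epsilon_0$.
\end{lemma}
\begin{proof}
These maps omit $p_1,p_2,p_3$. Apply Montel's theorem, then (\ref{eq.trap}).
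\end{proof}

\begin{lemma}\label{lem.slow}
Let $t_0\in\partial\cH\cap B$, and let $z$ be a point of the Fatou set of $f_{t_0}$ outside $\cA_{t_0}$. There is $c>0$ such that $N_t(z')\geq c|t-t_0|^{-1/2}$ for all $(t,z')$ near $(t_0,z)$.
\end{lemma}
\begin{proof}
The orbit $z_n$ of $z$ falls into a rotation domain or a parabolic basin. In both cases $\dist(z_n,J_{t_0})\geq c/(n+1)$. Julia sets are uniformly perfect \cite{MdR}, so the hyperbolic density of the Fatou set is comparable to $1/\dist(\cdot,J_{t_0})$. It is therefore $O(n+1)$ on the hyperbolic ball of radius $2$ about $z_n$. The map $f_{t_0}$ does not expand the hyperbolic metric. By induction, $f_t^n(z')$ is within hyperbolic distance $\frac12+Cn^2|t-t_0|$ of $z_n$, as long as this number is at most $1$. During this time it stays outside $\cA_{t_0}\supset T_t$.
\end{proof}

\subsection{Good scales}

\begin{proposition}\label{prop.resc}
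Let $\iota$ be a holomorphic map from a neighborhood of $0\in\C$ to $B$, with $\iota(0)=t_0\in\partial\cH$. Let $0<|\alpha|<1$, let $O$ be a domain with $\alpha O=O$, and put $\iota_k(\tau)=\iota(\alpha^k\tau)$. Suppose that every compact subset of $O$ is sent into $\cH$ by $\iota_k$ for large $k$. Then along one subsequence of $k$, for every outgoing $c_j$, suitable maps $\xi^j_{n_k}\circ\iota_k$ converge on $\D$ to a non-constant map $\Xi_j$. Moreover:
\begin{enumerate}
\item $\Xi_j(0)\in J_{t_0}$ and $\Xi_j(O\cap\D)\subset\cA_{t_0}$;
\item if $\tau\in\overline O\cap\D$ and $\Xi_j(\tau)\in\cA_{t_0}$, then a neighborhood of $\tau$ is sent into $\cH$ by $\iota_k$ for all large $k$ in the subsequence.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\tau_0\in O\cap\D$, and join it to $\alpha\tau_0$ by a chain of disks in $O$. Lemma \ref{lem.fast} gives $N_j(\iota_{k+1}(\tau_0))\leq N_j(\iota_k(\tau_0))+C$ for large $k$. Hence
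\begin{equation}\label{eq.linear}
N_j(\iota_k(\tau_0))=O(k).
\end{equation}
Let $\nu_j(k)$ be the minimum of $N_j\circ\iota_k$ on $\overline\D$. This sequence is non-decreasing and is $O(k)$. It tends to $\infty$ because $c_j(t_0)\notin\cA_{t_0}$. So there are $C'$ and infinitely many $k$ such that $\nu_j(k+1)-\nu_j(k)\leq C'$ for all outgoing $c_j$ simultaneously. For these $k$ take $n_k=\nu_j(k)-1$.

The maps $\xi^j_{n_k}\circ\iota_k$ omit the trap on $\D$, and omit $p_1,p_2,p_3$ on compact subsets of $O$. A subsequence converges on $\D\cup O$ to a map $\Xi_j$. We have $\Xi_j(0)\notin\cA_{t_0}$. On the other hand $f_{t_0}^{C'+1}\circ\Xi_j$ takes a value in $\overline{T_{t_0}}$ at some point with $|\tau|\leq|\alpha|$. So $\Xi_j$ is not constant. By Lemma \ref{lem.hurwitz}, $\Xi_j(O)$ lies in one Fatou component. If this component were not in $\cA_{t_0}$, Lemma \ref{lem.slow} would give $N_j(\iota_k(\tau_0))\geq c|\alpha|^{-k/2}$, against (\ref{eq.linear}). As $0\in\overline O$, this proves (1). Statement (2) follows from (P).
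\end{proof}

\subsection{Rescaling limits along a frozen curve}

\begin{proposition}\label{prop.rado}
Let $\omega:\D\to\partial\cH\cap B$ be frozen, with associated motion $h_w$. Let $D$ be a disk about $0$, and let $O\subset D$ be open with $0\in\partial O$. Let $\Theta_k:O\times\D\to\cH\cap B$ be holomorphic maps with $\Theta_k(\tau,w)\to\omega(w)$. Suppose that $\xi^j_{n_k}(\Theta_k(\tau,0))\to\Xi(\tau)$, where $\Xi$ is holomorphic and non-constant on $D$, and
\[\Xi(O)\subset\cA_{\omega(0)},\qquad \Xi(\partial O\cap D)\subset J_{\omega(0)}.\]
Then $\xi^j_{n_k}(\Theta_k(\tau,w))\to h_w(\Xi(\tau))$ on $O\times\D$.
\end{proposition}
\begin{proof}
The sequence is normal. Let $F$ be a limit. By Lemma \ref{lem.hurwitz}, $F(\tau,w)$ lies in the Fatou set of $f_{\omega(w)}$. Let $\tau$ tend to a point $\tau^*\in\partial O\cap D$. Any limit of the functions $F(\tau,\cdot)$ takes the value $\Xi(\tau^*)\in J_{\omega(0)}$ at $w=0$. By Lemma \ref{lem.hurwitz} again, it equals $h_w(\Xi(\tau^*))$.

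Fix $w$, and choose a coordinate on the sphere in which $J_{\omega(w)}$ is bounded. The function $F(\tau,w)-h_w(\Xi(\tau))$ is meromorphic on $O$ and tends to $0$ at $\partial O\cap D$. Extend it by $0$ to $D$. By Rad\'o's theorem (a continuous function that is holomorphic off its zero set is holomorphic), the extension is meromorphic on $D$. It vanishes on $\Xi^{-1}(J_{\omega(0)})$, which accumulates at $0$. So it vanishes identically.
\end{proof}

\section{Regular boxes}\label{sec.reg}

In this section $B$ is a regular box. We find in it a boundary map with a preperiodic critical point, and then use this map to prove that $m=1$.

\subsection{Landing at a preperiodic parameter}

An \textbf{invariant curve} of $f$ is a curve $\gamma$ with $f^p(\gamma(\sigma+1))=\gamma(\sigma)$ for some $p\geq1$. We use the following result.

\begin{theorem*}[Przytycki--Zdunik \cite{PZ}, Theorem A and its complement]
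Let $A$ be a periodic component of an attracting basin of a rational map. The repelling periodic points at which an invariant curve contained in $A$ lands are dense in $\partial A$.
\end{theorem*}

We need such a curve in a prescribed local piece of the basin. The proof below combines their coding tree with Lyubich's count of inverse branches \cite{Ly}.

\begin{lemma}\label{lem.access}
Let $f=f_{t_0}$ with $t_0\in\partial\cH\cap B$. Let $\Xi:\D\to\hat\C$ be non-constant, with $z_0=\Xi(0)\in J_{t_0}$, and suppose that it sends the half-disk $\re\tau>0$ into $\cA_{t_0}$. Then there are an invariant curve $\gamma\subset\cA_{t_0}$ landing at a repelling periodic point $x$, an integer $l$, and a path from a point of $(0,1)$ to a point $\tau^*\in\D$, with the following properties. The map $f^l\circ\Xi$ is univalent near $\tau^*$. It sends the path minus $\tau^*$ into $\cA_{t_0}$, and the end of the path onto the end of $\gamma$.
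\end{lemma}
\begin{proof}
Put $\infty$ at an attracting periodic point. Let $P$ be the closure of the postcritical set together with the attracting cycles. In $\cA_{t_0}$ it accumulates only at these cycles, so we may assume that it misses the boundary of the trap $T$. By Lemma \ref{lem.fast}, $\Xi(2^{-k})$ enters $T$ in $O(k)$ steps, whereas $z_0$ never enters $\overline T$. So for some $c>0$ and all large $n$, there is $\tau_n\in(0,e^{-cn})$ with $f^n(\Xi(\tau_n))\in\partial T$. We keep infinitely many $n$ for which these points lie on the same circle $S\subset\partial T$. Let $A\supset S$ be the Fatou component and $g$ its first return map.

Let $D_0$ be the number of critical values of $g$ on the sphere, and fix $k_0$ with $2^{k_0}>2D_0$. Choose $\gamma\subset A$ and $x$ by the theorem above, with $x$ not a critical value of $g^{k_0}$. Let $V$ be a disk about $x$ such that the double disk $2V$ avoids these critical values and the attracting cycles. We may assume that $\gamma\subset V$ and $b=\gamma(0)\notin P$.

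Let $M_k$ be the number of inverse branches $G$ of $g^k$ on $2V$ with $G(b)\in A$. Their images are disjoint, and $g|_A$ has degree at least $2$. So $M_{k_0}\geq2^{k_0}$ and $M_{k+1}\geq2(M_k-D_0)$. Thus $M_k$ grows exponentially. Since $f^n$ has $O(n)$ critical values, there is such a branch $G$, with $k=O(\log n)$, whose image avoids these critical values and $f^n(z_0)$.

Fix paths in $A\setminus P$ from $b$ to $S$ and from $b$ to each point of $g^{-1}(b)\cap A$. By induction on $k$, the points $b$ and $G(b)$ are joined by $k$ consecutive lifts of the latter paths. So $f^n(\Xi(\tau_n))$ is joined to $G(b)$ by $k+2$ pieces, each of which is an arc of $S$ or a lift of a fixed path. Lift this path by $f^n$, starting at $\Xi(\tau_n)$. It ends at $G'(b)$, where $G'$ is an inverse branch of some $f^l$ on $2V$ that omits $z_0$.

The circle $S$ and the fixed paths are covered by finitely many disks whose doubles lie in $A\setminus P$. All inverse branches on these doubles omit $z_0$ and $\infty$. By Koebe's theorem, $|z-z_0|$ varies by at most a fixed factor $K$ along each lifted piece, and also on $G'(V)$. Hence the lifted path, continued by $G'(\gamma)$ up to $G'(x)$, lies in a punctured disk about $z_0$ of radius $O(K^{k+3}e^{-cn})$. This radius tends to $0$. Since $\Xi$ is a covering from a punctured neighborhood of $0$ onto a punctured neighborhood of $z_0$, we can lift the path by $\Xi$, starting at $\tau_n$.
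\end{proof}

Let $x(t)$ be a repelling fixed point of $f_t^p$, with multiplier $\rho(t)$. Its Poincar\'e function $\psi_t:\C\to\hat\C$ is holomorphic in $t$, is univalent near $0$, and satisfies $\psi_t(0)=x(t)$ and $f_t^p(\psi_t(z))=\psi_t(\rho(t)z)$. Given a curve $\tg:\mathbb R\to\C^*$ with $\tg(\sigma+1)=\tg(\sigma)/\rho(t_0)$, put for $t$ near $t_0$
\begin{equation}\label{eq.curve}
\tg_t(\sigma)=\big(\rho(t_0)/\rho(t)\big)^\sigma\,\tg(\sigma),\qquad\text{so that}\quad\tg_t(\sigma+1)=\tg_t(\sigma)/\rho(t).
\end{equation}
If $\psi_{t_0}(\tg)\subset\cA_{t_0}$, then $\psi_t(\tg_t)\subset\cA_t$ for $t$ near $t_0$, because it suffices to check this for $\sigma\in[0,1]$.

\begin{proposition}\label{prop.landing}
There is $t_1\in\partial\cH\cap B$ near which
\[\xi^1_n(t)=\psi_t(u(t)),\qquad u(t_1)=0,\quad du(t_1)\neq0,\]
for some $n\geq1$, some repelling periodic point $x(t)$, and a holomorphic function $u$. Moreover, there is a component $\tilde A$ of $\psi_{t_1}^{-1}(\cA_{t_1})$, invariant under multiplication by $\rho(t_1)$, with the following property.
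\begin{itemize}
\item[$(*)$] For each compact $K\subset\tilde A$, every $t$ close enough to $t_1$ with $\rho(t)^ku(t)\in K$ for some $k \geq 0$ belongs to $\cH$.
\end{itemize}
In particular the hypersurface $\{u=0\}$ is contained in $\partial\cH$ near $t_1$.
\end{proposition}
\begin{proof}
Take a point of $\cH$ very close to $\partial\cH\cap B$, and a nearest boundary point $t_0$. The complex line $L$ through these two points contains a round disk in $\cH$ with $t_0$ on its boundary. So Proposition \ref{prop.resc} applies to a parametrization $\iota$ of $L$, with $\alpha=\frac12$ and $O$ the right half-plane. Apply Lemma \ref{lem.access} to $\Xi_1$, and replace $n_k$ by $n_k+l$. Let $\tg$ be the lift of the end of $\gamma$ by the local inverse of $\psi_{t_0}$, and define $\tg_t$ by (\ref{eq.curve}).

Put $u_k(t)=\psi_t^{-1}(\xi^1_{n_k}(t))$. On a small disk about $\tau^*$, the functions $u_k\circ\iota_k$ converge to a univalent function vanishing at $\tau^*$. Fix $\sigma_0$ large, and then $k$ large. By Rouch\'e's theorem, for each $\sigma\in[\sigma_0,\infty]$ the equation $u_k(t)=\tg_t(\sigma)$ has exactly one solution $t(\sigma)$ in the image of this disk under $\iota_k$. This solution is simple and continuous in $\sigma$. The point $t(\sigma_0)$ lies in $\cH$, by (P) applied along the path of Lemma \ref{lem.access}. By (P) again, $t(\sigma)\in\cH$ for all finite $\sigma$. Put $t_1=t(\infty)$, $n=n_k$ and $u=u_k$, and let $\tilde A$ be the component containing $\tg_{t_1}$.

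To prove $(*)$, we may assume that $K$ is connected and is a neighborhood of $\tg_{t_1}(0)$. Choose coordinates $(u,w)$ at $t_1$ with $L=\{w=0\}$. For $t$ near $t_1$, the condition $\rho(t)^ku\in K$ forces $k$ to be large and $u$ to be exponentially small in $k$. There $\rho(u,w)^k/\rho(0,w)^k$ is close to $1$, so $(\rho(t)^ku,w)$ are coordinates. Hence, for each large $k$, the condition defines a connected subset of a small polydisk. On this subset $\xi^1_{n+kp}(t)\in\psi_t(K)\subset\cA_t$, and the subset contains the point $t(k)\in\cH$. We conclude by (P).
\end{proof}

\subsection{Only one critical point leaves the basins}

\begin{proposition}\label{prop.regular}
No non-constant frozen curve through $t_1$ is contained in $\{u=0\}$. In particular $m=1$.
\end{proposition}
\begin{proof}
The second statement follows from the first and (\ref{eq.dim}). Let $\omega$ be a frozen curve in $\{u=0\}\subset\partial\cH$ with $\omega(0)=t_1$. Abbreviate $\psi_{\omega(w)}$ and $\rho(\omega(w))$ to $\psi_w$ and $\rho_w$. Write the points near $t_1$ as pairs $(u,t')$ with $t'\in\{u=0\}$.

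By $(*)$, Proposition \ref{prop.resc} applies to $\iota(u)=(u,t_1)$, with $\alpha=1/\rho_0$ and $O=\tilde A$. It gives limits $\Xi_1,\dots,\Xi_m$. We claim that $\Xi_j(\tau^*)\in J_{t_1}$ for $\tau^*\in\partial\tilde A\cap\D$. Otherwise $\Xi_j(\tau^*)\in\cA_{t_1}$, and a neighborhood of $\tau^*$ is sent into $\cH$ by $\iota_k$. Since $\xi^1_{n+kp}\circ\iota_k\to\psi_0$, Lemma \ref{lem.hurwitz} shows that $\psi_0(\tau^*)$ is in the Fatou set. But $\psi_0(\tau^*)\in\partial\cA_{t_1}=J_{t_1}$, a contradiction.

Shrink the domain of $\omega$, and let $D$ be a small disk about $0$. For $\tau\in\tilde A\cap D$ put
\[\Theta_k(\tau,w)=\Big(\rho_w^{-k}\,\psi_w^{-1}\big(h_w(\psi_0(\tau))\big),\ \omega(w)\Big),\]
where $\psi_w^{-1}$ is the local inverse at $x(\omega(w))$. Then $\Theta_k(\tau,0)=\iota_k(\tau)$, and
\[\xi^1_{n+kp}(\Theta_k(\tau,w))\longrightarrow h_w(\psi_0(\tau))\in\cA_{\omega(w)}.\]
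By (P), $\Theta_k$ sends each compact set into $\cH$ for large $k$. Proposition \ref{prop.rado} now gives $\xi^j_{n_k}(\Theta_k(\tau,w))\to h_w(\Xi_j(\tau))$ for all $j\leq m$. Choose $\tau$ so that no $\Xi_j(\tau)$ lands on an attracting cycle, and iterate until these points are in the trap. Proposition \ref{prop.frozen}, with $\omega_k=\Theta_k(\tau,\cdot)$, shows that $\omega$ is constant.
\end{proof}

\section{Neutral boxes}\label{sec.neu}

In this section $B$ is a neutral box with coordinates $(\lambda,w)$. Let $g_{\lambda,w}$ be the first return map at one point of the non-persistent cycle, and translate this point to $0$. For $|\lambda|<1$, let $\varphi_{\lambda,w}$ be the Koenigs function on the basin of $0$, with derivative $1$ at $0$, and let $\psi_{\lambda,w}$ now denote its local inverse. Consider a critical point attracted by this cycle. Some iterate $z(\lambda,w)$ of it lies in the basin of $0$ for $g_{\lambda,w}$. Put
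\[z_n=g^n_{\lambda,w}(z),\qquad \kappa(\lambda,w)=\varphi_{\lambda,w}(z(\lambda,w)).\]
Each $z_n$ is holomorphic on $B$, and $\kappa$ is holomorphic for $|\lambda|<1$.

Let $\lambda_\theta=e^{2\pi i\theta}$ be a value of $\lambda$ with $\theta$ Diophantine. Then $g_{\lambda_\theta,w}$ has a Siegel disk $\Delta_w$, linearized by $\psi_{\lambda_\theta,w}:D(0,r(w))\to\Delta_w$. We use two classical facts.
\begin{itemize}
\item[(S1)] If the boundary of a Siegel disk moves holomorphically, then $\log r$ is pluriharmonic (Sullivan; see \cite{BP,BC2}). This applies here by Lemma \ref{lem.stable}. So $r=|\hat r|$ with $\hat r$ holomorphic, and $\zeta\mapsto\psi_{\lambda_\theta,w}(\hat r(w)\zeta)$ parametrizes $\Delta_w$ by $\D$, holomorphically in $w$.
\item[(S2)] In a Stolz angle at $\lambda_\theta$ we have $|\lambda^n-1|\geq c|\lambda_\theta^n-1|$ for all $n$. So the iterative proof of Siegel's theorem \cite[II.6]{CG} applies uniformly to $g_{\lambda,w}$, which is close to a rotation in the coordinate of (S1). As $\lambda\to\lambda_\theta$ in the angle, $\psi_{\lambda,w}$ is therefore defined, univalent and convergent to $\psi_{\lambda_\theta,w}$ on compact subsets of $D(0,r(w))$, locally uniformly in $w$.
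\end{itemize}

\subsection{Boundary values of the Koenigs coordinate}

\begin{lemma}\label{lem.bv}
For almost every $\theta$, the function $\kappa(\lambda,\cdot)$ has a non-tangential limit $\kappa^*$ at $\lambda_\theta$, which is holomorphic in $w$ and satisfies $|\kappa^*|\leq r$. If $|\kappa^*(w)|<r(w)$, then for some $N$ and all $w'$ near $w$,
\[z_N(\lambda_\theta,w')=\psi_{\lambda_\theta,w'}\big(\lambda_\theta^N\kappa^*(w')\big).\]
\end{lemma}
\begin{proof}
Fix a Diophantine $\theta$, a Stolz angle at $\lambda_\theta$, and a compact set of values of $w$. By (S2) there is $\delta>0$ such that, for $\lambda$ in the angle near $\lambda_\theta$, the disk $D(0,2\delta)$ lies well inside the domain of linearization. Its points then enter $D(0,\delta)$ in $O(1/(1-|\lambda|))$ steps. Let $E(\lambda)$ be the first $n$ with $|z_n|<\delta$. By Lemma \ref{lem.fast}, if $|\lambda'-\lambda|\leq\epsilon(1-|\lambda|)$ with $\epsilon$ small, then $|z_{E(\lambda)}(\lambda',w)|<2\delta$. Hence $E(\lambda')\leq E(\lambda)+C/(1-|\lambda|)$. Summing a geometric series along a chain of such steps, we get
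\begin{equation}\label{eq.E}
E(\lambda)\leq C/(1-|\lambda|).
\end{equation}
Since $\kappa=\lambda^{-E}\varphi(z_E)$, the function $\kappa$ is bounded in the angle. By Plessner's theorem \cite[Ch.~6]{Po}, $\kappa(\cdot,w)$ has a finite non-tangential limit at almost every point. Apply this to a countable dense set of $w$. Vitali's theorem then gives the holomorphic limit $\kappa^*$.

Fix $w$, and put $\lambda=\lambda_\theta e^{-\tau/N}$ with $\re\tau>0$. By (\ref{eq.E}), for $\tau$ real and large enough, and then $N$ large,
\begin{equation}\label{eq.zN}
z_N(\lambda,w)=\psi_{\lambda,w}\big(\lambda^N\kappa(\lambda,w)\big).
\end{equation}
Let $N\to\infty$ along a sequence with $\lambda_\theta^N\to1$. The left side is a normal family on the half-plane. Its limit $\Xi(\tau)$ equals $\psi_{\lambda_\theta,w}(e^{-\tau}\kappa^*(w))$ for large real $\tau$. If $\kappa^*(w)\neq0$, then $\Xi$ is not constant, so it takes its values in $\Delta_w$ by Lemma \ref{lem.hurwitz}. Therefore $\psi_{\lambda_\theta,w}^{-1}\circ\Xi=e^{-\tau}\kappa^*(w)$ on the whole half-plane, and $|\kappa^*(w)|\leq r(w)$.

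Suppose that the inequality is strict, and fix $N$ large. By (S2), the right side of (\ref{eq.zN}) is defined and analytic as $\tau$ decreases to $0$ along the real axis, for $w$ and for nearby values. So (\ref{eq.zN}) persists, and we let $\tau\to0$.
\end{proof}

\subsection{Critical orbits captured by the Siegel disk}

\begin{lemma}\label{lem.capture}
For $\theta$ as in Lemma \ref{lem.bv}, the function $\kappa^*/\hat r$ is constant.
\end{lemma}
\begin{proof}
It takes its values in $\overline\D$. If it takes a value of modulus $1$, it is constant. Otherwise it suffices to show that its derivative vanishes at each point where it is not zero. Restrict to a small holomorphic disk $w\in\D$ centered at such a point, and use the coordinate $\zeta\in\D$ of (S1) on $\Delta_w$. By Lemma \ref{lem.bv}, the point $z_N(\lambda_\theta,w)$ has coordinate $a(w)=\lambda_\theta^N\kappa^*(w)/\hat r(w)$. We must prove that $a'(0)=0$.

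\medskip\noindent\textbf{Step 1}. Periodic points near the rotation.

Let $p/q$ run through the convergents of $\theta$. All estimates hold as $q\to\infty$, uniformly for $(\zeta,w)$ in compact sets. Put $\lambda=\lambda_\theta e^{s/q^2}$ with $|s|\leq10$. In our coordinate,
\[g_{\lambda,w}(\zeta)=\lambda_\theta\,\zeta\,\exp\big(sq^{-2}G(sq^{-2},\zeta,w)\big),\]
with $G$ holomorphic and equal to $1$ at $\zeta=0$. The first $q$ iterates are therefore within $O(1/q)$ of those of the rotation. The mean value of $G$ on circles is $1$ and the rotation is uniquely ergodic, so
\[q\log\big(g_{\lambda,w}^q(\zeta)/\zeta\big)=2\pi i\,q(q\theta-p)+s+o(1),\qquad |q(q\theta-p)|\leq1.\]
This function of $s$ has a unique zero $s_q(\zeta,w)$, which is holomorphic in $(\zeta,w)$. We have $\re s_q(0,w)=0$ and $s_q(\zeta,w)-s_q(0,w)\to0$. For $s=s_q(\zeta,w)$ the point $\zeta$ is fixed by $g^q_{\lambda,w}$, and implicit differentiation gives its multiplier
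\begin{equation}\label{eq.mult}
1-(1+o(1))\,q^{-1}\zeta\,\partial_\zeta s_q.
\end{equation}
Let $S_q(w)=\{\zeta:\re s_q(\zeta,w)<0\}$. For $\zeta\in S_q(w)$ the corresponding map lies in $\cH$, so $\zeta$ is a repelling periodic point of it.

\medskip\noindent\textbf{Step 2}. The sets $S_q(w)$ do not twist.

We work in a fixed compact annulus of $\D^*$. The set $S_q(w)$ has the following properties.
\begin{enumerate}
\item[(a)] It contains no closed curve winding around $0$. This follows from the maximum principle.
\item[(b)] It meets every circle about $0$. This follows from the mean value property, since $s_q$ is not constant in $\zeta$ (no iterate is the identity).
\item[(c)] Together with any curve, it contains a curve $o(1)$-close to any given rotated copy. Indeed $s_q$ is constant on each periodic orbit, and these orbits shadow the rotation.
\item[(d)] It contains a curve $o(1)$-close to any given radial segment.
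\end{enumerate}
For (d), put $Y=-\zeta\partial_\zeta s_q$. Since (\ref{eq.mult}) has modulus greater than $1$ on $S_q(w)$, we have there $Y\neq0$ and $|\arg Y|\leq\frac\pi2+\epsilon_q$, with $\epsilon_q\to0$. So $\re s_q$ decreases along the vector field $\dot\zeta=\zeta\exp(-i\sqrt{\epsilon_q}\arg Y)$. Its trajectories stay in $S_q(w)$ and are almost radial, and (b), (c) provide the starting point.

It follows that the variation of $\arg\zeta$ along any curve of $S_q(w)$ in the annulus is $o(1)$. Otherwise, by (c), finitely many rotated copies of such a curve would join consecutive curves given by (d), all around the annulus. This would contradict (a).

\medskip\noindent\textbf{Step 3}. Conclusion.

Fix $R\in(|a(0)|,1)$. By (d), choose curves in $S_q(0)$ converging to the radial segment from $a(0)$ to the circle $|\zeta|=R$. Each of their points is a repelling periodic point of a map $(\lambda,0)$ with $|\lambda|<1$. Continue it over $w\in\D$, keeping $\lambda$ fixed. These continuations form a normal family. By Lemma \ref{lem.hurwitz} and Hurwitz's theorem, their limits stay in $\Delta_w\setminus\{0\}$. So for each $w$ and large $q$, the transported curve lies in a fixed compact annulus, and it lies in $S_q(w)$.

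Pass to a subsequence along which its two endpoints converge as functions of $w$. The inner endpoint never equals $z_N(\lambda,w)$, which is in the Fatou set, and the two have the same limit at $w=0$. By Hurwitz's theorem the inner endpoint tends to $a(w)$. The outer endpoint tends to a holomorphic function $b:\D\to\D$ with $|b(0)|=R$. By Step 2, $b/a$ is real, hence constant. The Schwarz lemma gives
\[\left|\frac{a'(0)}{a(0)}\right|=\left|\frac{b'(0)}{b(0)}\right|\leq\frac{1-R^2}{R}.\]
Let $R\to1$.
\end{proof}

\subsection{Only one critical point is involved}

\begin{proposition}\label{prop.neutral}
In a neutral box, the non-persistent cycle attracts exactly one critical point for $|\lambda|<1$, and $m=1$.
\end{proposition}
\begin{proof}
The cycle attracts at least one critical point. Suppose that it attracts two, with functions $\kappa_1$ and $\kappa_2$. Fix $w$ and $w'$. By Lemma \ref{lem.capture},
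\[\kappa_1(\lambda,w)\,\kappa_2(\lambda,w')-\kappa_2(\lambda,w)\,\kappa_1(\lambda,w')\]
has non-tangential limit $0$ at almost every point of an arc. By Privalov's uniqueness theorem \cite[Ch.~6]{Po} it vanishes identically. So $\kappa_1/\kappa_2$ is a function of $\lambda$ alone, against Corollary \ref{cor.indep}.

Thus all but one of $c_1,\dots,c_m$ are outgoing. Suppose that $m\geq2$. By (\ref{eq.dim}) there is a non-constant frozen curve $\omega(w)=(\lambda_0,\omega'(w))$ with $|\lambda_0|=1$. Put
\[\Theta_k(\tau,w)=\big(\lambda_0\exp(-2^{-k}\tau),\ \omega'(w)\big).\]
Proposition \ref{prop.resc} applies to $\iota_k=\Theta_k(\cdot,0)$, with $O$ the right half-plane. The imaginary axis is sent into $\partial\cH$. So by statement (2) of that proposition, the limits $\Xi_j$ send it into the Julia set. Proposition \ref{prop.rado} therefore applies to each outgoing $c_j$. Choose $\tau$ as in the proof of Proposition \ref{prop.regular}. The last sentence of Proposition \ref{prop.frozen} then applies to $\omega_k=\Theta_k(\tau,\cdot)$, and shows that $\omega$ is constant. This is a contradiction.
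\end{proof}

\section{Cusps}\label{sec.cusp}

We return to a regular box and to the notation of Proposition \ref{prop.landing}. We know that $m=1$. Put $f=f_{t_1}$, $\psi=\psi_{t_1}$ and $c(t)=c_1(t)$. The goal of this section is the following.

\begin{thmx}\label{thm.B}
If $c(t)$ lies in a periodic Fatou component for $t\in\cH\cap B$, then $t_1$ is a limit of geometrically finite cusps in $\partial\cH$.
\end{thmx}

The orbit of $f(c(t_1))$ contains no critical point. So there are charts $\chi_t$, defined near $0$, with $f_t^{n-1}\circ\chi_t=\psi_t$ and $\chi_t(u(t))=f_t(c(t))$. Let $P$ be the closure of the postcritical set of $f$ together with the attracting cycles. It is countable and does not contain $c(t_1)$. Let $V$ be a disk about $c(t_1)$ whose closure misses $P$. Let $D_\eta=D(0,\eta)$, and let $U_t$ be the component of $f_t^{-1}(\chi_t(D_\eta))$ containing $c(t)$. For $\eta$ small and $t$ near $t_1$, we have $U_t\Subset V$ and $f_t|_{U_t}$ has degree $2$.

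Choose $\tg:\mathbb R\to\tilde A$ with $\tg(\sigma+1)=\tg(\sigma)/\rho(t_1)$ and $\tg([0,\infty))\Subset D_\eta$. We require that $\psi(\tg)$ avoid the grand orbits of the attracting cycles and of the other critical points. The curve $\chi_{t_1}(\tg([0,\infty)))$ has two preimages $\gamma^\pm$ in $U_{t_1}$. Both land at $c(t_1)$.

\subsection{Access from a periodic component}

\begin{lemma}\label{lem.side}
Under the hypothesis of Theorem \ref{thm.B}, one of $\gamma^\pm$ lies in a periodic Fatou component of $f$.
\end{lemma}
\begin{proof}
By (\ref{eq.dim}) and Proposition \ref{prop.regular}, there is a frozen curve through $t_1$, with parameter $s$, on which $u=s^\nu$ for some $\nu\geq1$. We index objects by $s$. Call a continuous family of points $z_s$ \emph{carried} if $f_s^N(z_s)=H_s(y)$ for some fixed $N$ and $y$. The critical points other than $c$ are carried. A carried point can be continued, uniquely, as long as its orbit meets no critical point. So if two carried families meet and the orbit of one of them avoids the critical points, then they coincide.

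Continue $\tg$ to $\tg^s$ so that the points $\psi_s(\tg^s(\sigma))$ are carried. For small $s$ this is possible on $[0,1]$, and then everywhere by self-similarity. Put
\[Y_s=\chi_s\big(\tg^s([0,\infty))\big),\qquad X_s=f_s^{-1}(Y_s)\cap U_s.\]
The orbits of the points of $Y_s$ avoid the critical points. By Rouch\'e's theorem, there is a path $s(\sigma)\to0$, defined for $\sigma\geq\sigma_1$, with $s(\sigma)^\nu=\tg^{s(\sigma)}(\sigma)$. Along it $c\in X_s$, and by $(*)$ it lies in $\cH$ if $\sigma_1$ is large.

At the parameter $s(\sigma_1)$, the hypothesis gives a path in a Fatou component from the trap to $c$. We may take it disjoint from the grand orbits of the other critical points. Stop it at the first point whose forward orbit meets $X_s$, and apply the corresponding iterate. We obtain a path $\beta:[0,1]\to\cA_s$ starting in the trap, with $\beta(1)\in X_s$, such that the orbits of $\beta([0,1))$ miss $X_s$.

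Carry $\beta([0,1))$ along $s(\sigma)$, for $\sigma_1\leq\sigma\leq\infty$. Suppose that an iterate of one of its points met $X_s$ at some time. The next iterate would then coincide with a carried point of $Y_s$ at all earlier times. By continuity, the iterate itself would lie in $X_s$ already at time $\sigma_1$, which is false. So these orbits meet no critical point, and the continuation reaches $s=0$.

The image of $\beta(1)$ lies in $Y_s$ and is carried too. So a fixed final part of the image of $\beta$ stays in $\chi_s(D_\eta)$, and the corresponding part of $\beta$ stays in $U_s$. At $s=0$ we therefore get a path in $\cA_{t_1}$ from the trap to $X_0=\gamma^+\cup\gamma^-$.
\end{proof}

\subsection{A quadratic-like family}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.B}}]
We construct a family of quadratic-like maps near $t_1$, in the manner of \cite{Mc5}, and show that its cusp lies on $\partial\cH$. Say that $\gamma^+$ lies in the periodic component $A$. Choose $i$ so that $\Psi_t=f_t^i\circ\psi_t$ satisfies $\Psi_{t_1}(\tilde A)\subset A$. As for any Poincar\'e function, $\Psi_{t_1}$ is a covering over the complement of $P$. Lift a path in $A\setminus P$ from $\Psi_{t_1}(\tg(0))$ to $\gamma^+(0)$. This gives a path $\delta\subset\tilde A$ from $\tg(0)$ to a point $\tilde b$, and a branch of $\Psi_{t_1}^{-1}$ near $\overline V$ sending $\gamma^+(0)$ to $\tilde b$. The branch persists for $t$ near $t_1$. Fix $R$ so that $D(0,R/2)$ contains $\delta$ and $\Psi_t^{-1}(V)$.

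\medskip\noindent\textbf{Step 1}. The family and its cusp.

Restrict $t$ to a line through $t_1$ transverse to $\{u=0\}$. For large $k$, use $a=\rho(t)^ku(t)$ as a parameter in the disk $|a|\leq R$. The corresponding $t$ tend uniformly to $t_1$ as $k\to\infty$. Define
\[F_a=\rho(t)^k\,\chi_t^{-1}\circ f_t\circ\Psi_t:\ \Psi_t^{-1}(U_t)\longrightarrow D(0,\eta|\rho(t)|^k).\]
This map is quadratic-like, its critical value is $a$, and $\Psi_t\circ F_a=f_t^{\,i+kp+n}\circ\Psi_t$. We can write $F_a(\tau)=a+\rho(t)^ky_t(\tau)^2$, where $y_t$ is univalent and vanishes at $\Psi_t^{-1}(c(t))$. Let $\tau_\pm$ be the two fixed points of $F_a$. The function
\[\Delta(a)=\tfrac14\rho(t)^k\big(y_t(\tau_+)-y_t(\tau_-)\big)^2\]
is holomorphic, and converges to $\Psi_{t_1}^{-1}(c(t_1))-a$ as $k\to\infty$. So for large $k$ it has a single zero $a_*$, which is simple. At $a_*$ the map $f_t$ has a parabolic cycle. This cycle must attract $c(t)$, so $f_t$ is a geometrically finite cusp. It remains to prove that $a_*\in\partial\cH$.

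\medskip\noindent\textbf{Step 2}. An invariant curve.

Define $\tg_t$ by (\ref{eq.curve}), with base point $t_1$. Let $\beta_a:[0,1]\to\C$ follow $\tg_t$ from $\tg_t(-k)=\rho(t)^k\tg(0)$ to $\tg(0)$, then follow $\delta$, and then follow a short segment to the $F_a$-preimage of $\tg_t(-k)$ near $\tilde b$. This path lies in the range of $F_a$, and $\Psi_t(\beta_a)\subset\cA_t$. Extend it by $F_a(\beta_a(\sigma+1))=\beta_a(\sigma)$ until it meets the critical value $a$. Let $\mathcal R$ be the set of parameters for which it does meet $a$. For these parameters $c(t)\in\cA_t$, so $\mathcal R$ is disjoint from $\partial\cH$.

If $a\in\mathcal R$ and $|a|=R$, then $a$ lies on the first piece $\tg_t([-k,0])$, since all other pieces lie in $D(0,R/2)$. So $a$ is close to the compact set $\tg(\mathbb R)\cap\{|a|=R\}\subset\tilde A$. By $(*)$, such parameters belong to $\cH$.

\medskip\noindent\textbf{Step 3}. Monodromy.

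Let $a\notin\mathcal R\cup\{a_*\}$. Then $\beta_a$ is an infinite invariant curve whose points escape under $F_a$. As for a fixed external ray, it lands at a fixed point that is repelling or has multiplier $1$ \cite[\S\S16, 18]{Mi}. Since $a\neq a_*$, the point is repelling. Landing at a repelling point is stable under perturbation \cite[App.~B]{GM}. So $\mathcal R\cup\{a_*\}$ is compact, and on its complement the landing point is a continuous choice of one of $\tau_\pm$. Hence $\Delta$ has a continuous square root there, and no Jordan curve in the complement surrounds $a_*$.

Therefore the component $\mathcal C$ of $\mathcal R\cup\{a_*\}$ containing $a_*$ reaches the circle $|a|=R$. By Step 2 it meets $\cH$. It is connected and not contained in $\cH$, so it meets $\partial\cH$. It can do so only at $a_*$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.A}}]
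By Propositions \ref{prop.adapted}, \ref{prop.regular} and \ref{prop.neutral}, every open set meeting $\partial\cH$ contains an adapted box with $m=1$. So the set in question is dense. It is open because being attracted is an open condition and no map in $\partial\cH$ is hyperbolic.
\end{proof}

\begin{proof}[\textbf{Proof of the Main Theorem}]
Let $B$ be an adapted box. If $B$ is neutral, take $\lambda$ to be a root of unity. The resulting map lies in $\partial\cH$ and has a parabolic cycle. This cycle attracts $c_1$, and the other critical points lie in $\cA_t$. So the map is a geometrically finite cusp. If $B$ is regular, then $f_{t_1}$ is geometrically finite, because $c_1$ is preperiodic and the other critical points are attracted. If moreover $\cH$ is capture-free, Theorem \ref{thm.B} gives geometrically finite cusps in $\partial\cH\cap B$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor.A}}]
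For the components in (1), every Fatou component is fixed, so they are capture-free. Under the hypothesis of (2), Proposition \ref{prop.neutral} shows that there is no neutral box. So the regular boxes cover an open and dense subset of $\partial\cH$.
\end{proof}

\appendix
\section*{Appendices}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{Lifting a motion of the trap}

This is a variant of the pullback argument of \cite{McS}.

\begin{lemma}\label{lem.lift}
Let $g_w$, $w\in\D$, be a holomorphic family in $\Lambda$. Let $T$ be an open set with $g_0(T)\subset T$, and let $H_w$ be a holomorphic motion of $T$ with $H_w\circ g_0=g_w\circ H_w$. In the polynomial case assume that $\infty\in T$ and $H_w(\infty)=\infty$. Let $E\subset T$, and suppose that for each $w$ the orbit of each critical value of $g_w$ either meets $H_w(E)$ or never meets $H_w(T)$. Then $H_w$ extends to an equivariant holomorphic motion of $T\cup X$, where $X$ is the set of points whose $g_0$-orbit enters $T$ and misses $E$. On $X$ it is locally of the form $g_w^{-n}\circ H_w\circ g_0^n$.
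\end{lemma}
\begin{proof}
We argue by induction on the entry time. Let $z\in X\setminus T$, and suppose that the motion of $g_0(z)$ is already defined. The $g_w$-orbit of $H_w(g_0(z))$ meets $H_w(T)$, and by injectivity it misses $H_w(E)$. So this point is never a critical value, and it lifts uniquely to a holomorphic function $H_w(z)$ with $H_0(z)=z$. Suppose that $H_w(z)=H_w(z')$ for some $w$. Then $g_0(z)=g_0(z')$ by induction, and $z=z'$ by uniqueness of the lift.
\end{proof}

\subsection{Area of the backward orbit of a small disk}

The bound on the degree below follows an argument of Ma\~n\'e; see \cite{CJY}.

\begin{lemma}\label{lem.area}
Let $y$ be a non-periodic point in an attracting basin of $f\in\Lambda$. There are $C,\beta>0$ such that, for all $g$ near $f$ and all small $\epsilon$, the set $\bigcup_{n\geq0}g^{-n}(\overline D(y,\epsilon))$ has spherical area at most $C\epsilon^\beta$.
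\end{lemma}
\begin{proof}
Put $\infty$ at a point of the attracting cycle. Choose $r_0$ so that, for $g$ near $f$, the sets $g^{-n}(D(y,r_0))$ are pairwise disjoint and uniformly bounded. Each critical point lies in at most one of them. Put $N=2^{2d-2}$.

Choose $\delta$ so that all preimage components under $g$ of a simply connected domain of diameter less than $\delta$ are simply connected. Let $U$ be a simply connected component of $g^{-n}(D(y,r))$, $r\leq r_0$, on which $g^n$ has degree at most $N$. By a modulus estimate, there is a uniform $\vartheta\in(0,1)$ such that the components of $U\cap g^{-n}(D(y,\vartheta r))$ have diameter less than $\delta$.

Pull $D(y,r_0)$ back along any backward orbit of $y$, and multiply the radius by $\vartheta$ whenever the next pullback would contain a critical point. This happens at most $2d-2$ times, and all pullbacks remain simply connected. Hence, with $r_1=\vartheta^{2d-2}r_0$, the map $g^n$ has degree at most $N$ on every component $U$ of $g^{-n}(D(y,r_1))$.

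Put $K=U\cap g^{-n}(\overline D(y,\epsilon))$. The condenser $(U,K)$ has capacity at most $2\pi N/\log(r_1/\epsilon)$. By Carleman's inequality \cite{PS}, its capacity is at least $4\pi/\log(\operatorname{area}U/\operatorname{area}K)$. So $\operatorname{area}K\leq(\epsilon/r_1)^{2/N}\operatorname{area}U$. Sum over the disjoint sets $U$.
\end{proof}

\end{document}
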